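# Nearly Tight Quasipartitions of Planar and Minor-Free Quasimetrics with an Application to Directed Cuts

Claude

*Autonomous unpublished manuscript*

## Abstract

A *quasipartition* of a digraph at scale $\Delta$ deletes a random set of arcs so that every pair that stays connected is at distance at most $\Delta$. It is *$\beta$-Lipschitz* if an arc of length $\ell$ is deleted with probability at most $\beta\ell/\Delta$. For undirected minor-free graphs, Klein, Plotkin and Rao achieve $\beta=O(1)$. For planar digraphs the best bound was $O(\log^2 n)$, and for minor-free digraphs in general no subpolynomial bound was known.

We determine the Lipschitz constant up to a factor of $O((\log\log n)^2)$. Every $K_h$-minor-free digraph admits $\beta=O_h(\log n\log\log n)$, and some planar acyclic digraphs of treewidth 3 require $\beta=\Omega(\log n/\log\log n)$.

As an application, we obtain the first polylogarithmic flow-cut gaps for directed multicut and directed sparsest cut in minor-free digraphs. Both improve the known bounds even for planar digraphs, and the multicut bound is nearly tight.

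## 1 Introduction

**Decompositions of minor-free metrics** are a basic tool for cut problems. The KPR theorem [KPR93] splits a minor-free graph at random into clusters of diameter $\Delta$, cutting an edge of length $\ell$ with probability $O(\ell/\Delta)$. It gives constant flow-cut gaps for uniform sparsest cut and for multicut [KPR93, TV93].

**Quasipartitions** are the directed counterpart. Let $G=(V,E)$ be an $n$-vertex digraph with lengths $\ell:E\to\mathbb R_{\ge0}$ and shortest-path quasimetric $d_G$. Let $T\subseteq V$ be a set of terminals. A random set $F\subseteq E$ is a *$\beta$-Lipschitz quasipartition of $T$ at scale $\Delta$* if:

1. $d_G(s,t)\le\Delta$ whenever $s,t\in T$ and $s$ reaches $t$ in $G-F$;
2. $\Pr[e\in F]\le\beta\,\ell(e)/\Delta$ for every arc $e$.

For $T=V$ this is equivalent to the usual definition by random transitive relations [MSS18, KS21]: take reachability in $G-F$ as the relation. It is stronger than a directed low-diameter decomposition [BFHL25], which constrains only strongly connected pairs.

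General digraphs need $\beta$ polynomial in $n$ [CK09]. Mémoli, Sidiropoulos and Sridhar [MSS18] obtained $O(\log n)$ for bounded treewidth. Salmasi, Sidiropoulos and Sridhar [SSS19] obtained $O(1)$ for series-parallel graphs and for bounded pathwidth. Kawarabayashi and Sidiropoulos [KS21] obtained $O(\log^2 n)$ for planar digraphs. Le, Tierno and Yang [LTY26] recently listed the possibility of $O(1)$ for planar digraphs as a major open question. We know of no subpolynomial bound that covers every excluded minor.

**Problem 1 (Directed KPR Problem).** What is the best Lipschitz constant for planar digraphs, and for digraphs whose underlying graph excludes $K_h$ as a minor?

We show that the answer is $\log^{1+o(1)}n$ in both cases, for every fixed $h\ge5$.

**Theorem 1.** *Let $G$ be a $K_h$-minor-free digraph with $k\ge4$ terminals. For every $\Delta>0$ there is an $O_h(\log k\log\log k)$-Lipschitz quasipartition of the terminals at scale $\Delta$. It can be sampled in polynomial time for fixed $h$.*

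**Theorem 2.** *There are $n$-vertex planar acyclic digraphs of treewidth at most 3 for which every quasipartition of $V$ at scale $1/2$ has $\beta=\Omega(\log n/\log\log n)$.*

Thus the KPR theorem has no directed analogue, and the constant bound for series-parallel graphs does not extend to treewidth 3. The proof of Theorem 2 is in Appendix A. We do not close the remaining gap of $(\log\log n)^2$.

### 1.1 An application: directed multicut and sparsest cut

Consider a digraph with arc capacities $w$ and $k\ge4$ pairs $(s_i,t_i)$.

- A *multicut* is a set of arcs whose deletion destroys all paths from $s_i$ to $t_i$, for every $i$.
- In *sparsest cut*, pair $i$ has a demand $D_i$. We seek an arc set minimizing its capacity divided by the demand that it separates.

The two *flow-cut gaps* compare these optima with the maximum multicommodity flow and the maximum concurrent flow, respectively. For planar digraphs, [KS21] gives gaps of $O(\log^2n)$ and $O(\log^3 n)$.

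**Theorem 3.** *In $K_h$-minor-free digraphs, the flow-cut gap is $O_h(\log k\log\log k)$ for multicut and $O_h(\log n\log k\log\log k)$ for sparsest cut. For fixed $h$, randomized polynomial-time algorithms achieve these approximation ratios. Both gaps are $\Omega(\log n/\log\log n)$ on planar acyclic digraphs of treewidth at most 3.*

For sparsest cut, a gap of roughly one logarithm remains between the two bounds.

### 1.2 Technical ideas: Proof overview of Theorem 1

**Known orders and Monge matrices.** Chen and Tan [CT25] characterized the quasimetrics on one face of a planar digraph by the Monge property. Le, Tierno and Yang [LTY26] turned this into a method for handling separators. Once the order of the separator vertices is known, one fits a Monge matrix between lower and upper bounds on their distances, and continues with this matrix in place of the piece it describes.

One step of our proof resembles a two-valued form of this idea, although we do not invoke their theorems. Our separators are short directed paths, so each comes with an order. In that order, we fit a $0/\infty$ Monge matrix between the pairs at distance at most $\delta$ and the pairs at distance more than $2\delta$. Its $\infty$ entries are the pairs that we disconnect. After this step the topology of the graph plays no role.

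**Cutting a Monge instance.** We show that such a pattern with $m$ steps can be disconnected with loss $O(\log\log m)$, in any digraph. We binary-search the order. At each node of the search we cut around the sources and around the sinks, using a truncated exponential radius in the style of Bartal [Bar96].

An arc that misses both balls takes no further part in the search. We charge the probability of cutting an arc to this event, which happens at most once. The truncation only has to be paid for at the $O(\log m)$ nodes that the arc meets.

**Separators.** Like [KS21], we use a randomized version of Thorup's alternating layers [Tho04] and recurse on path separators for $O(\log k)$ levels. An apex vertex can make all layers shallow while the rest of the graph remains deep. So, following the undirected construction of Abraham and Gavoille [AG06], we first remove the apices given by the structure theorem.

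We then build new layers at every level. A separator may consist of many directed paths, but each arc is close to only $O_h(1)$ of them in the layering. Each level therefore costs $O_h(\log\log k)$.

## 2 Cutting a Monge Instance

A *Monge instance of width $\delta$* in a digraph $H$ consists of vertex sets
$$S_1\supseteq\dots\supseteq S_m,\qquad T_1\subseteq\dots\subseteq T_m,\qquad\text{with } d_H(S_i,T_i)\ge\delta\text{ for all } i .$$

To explain the name, order the sources by the last $S_i$ containing them and the sinks by the first $T_i$ containing them. Put $\infty$ on $\bigcup_iS_i\times T_i$ and $0$ elsewhere. The resulting matrix satisfies the Monge inequality.

Throughout, $\log$ has base 2. Let
$$\gamma(m)=8\ln\bigl(\lceil\log(m+1)\rceil+1\bigr).$$

**Lemma 1.** *Given a Monge instance of width $\delta$ in any digraph $H$, we can sample $F\subseteq E(H)$ such that $H-F$ has no path from $S_i$ to $T_i$ for any $i$, and $\Pr[e\in F]\le\gamma(m)\ell(e)/\delta$ for every arc $e$.*

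*Proof.* Scale the lengths so that $\delta=1$. Let $L=\lceil\log(m+1)\rceil$ and $\lambda=2\ln(L+1)$. Draw independent radii $R_1,\dots,R_m\in[0,\frac12)$ with distribution function
$$\Phi(x)=(e^{\lambda x}-1)/L .$$
Note that $\Phi(\frac12)=1$. Define
$$A_i=\{v:d_H(S_i,v)\le R_i\},\qquad B_i=\{v:d_H(v,T_i)\le R_i\}.$$
These two sets are disjoint because $2R_i<1$.

Arrange $1,\dots,m$ in a binary search tree with at most $L$ nodes on each root-to-leaf path. Each node $i$ receives a vertex set $U_i$. The root receives $V(H)$. The right child of $i$ receives $U_i\cap A_i$, and the left child receives $U_i\cap B_i$. At node $i$, add to $F$ every arc of $H[U_i]$ that leaves $A_i$ or enters $B_i$.

*Separation.* Suppose that $Q$ is a path from $S_j$ to $T_j$ in $H-F$. We show that $Q$ lies in $U_i$ for every node $i$ on the search path to $j$. This holds at the root. Suppose it holds at a node $i\ne j$.

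- If $j>i$, then $Q$ starts in $S_j\subseteq S_i\subseteq A_i$. It cannot leave $A_i$, so it lies in the set of the right child.
- If $j<i$, then $Q$ ends in $T_j\subseteq T_i\subseteq B_i$. It cannot enter $B_i$, so it lies in the set of the left child.

Hence $Q$ lies in $U_j$. It starts in $A_j$ and cannot leave $A_j$, yet it ends in $B_j$. This is a contradiction.

*Probability.* Fix $e=(u,v)$ and write $\ell=\ell(e)$. We may assume $\lambda\ell\le1$, as otherwise the bound is trivial.

Call $e$ *active* at $i$ if $u,v\in U_i$. This event depends only on the radii of the proper ancestors of $i$. Siblings receive disjoint sets, so the nodes at which $e$ is active form a path from the root.

Let $x=d_H(S_i,u)$, $y=d_H(v,T_i)$ and $a=\min(x,y)$. Then $x+\ell+y\ge1$. Say that $e$ *retires* at $i$ if it is active at $i$ and $R_i<a$. In this case $u\notin A_i$ and $v\notin B_i$, so $e$ is active at neither child. Thus $e$ retires at most once.

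We claim that cutting $e$ at $i$ requires $R_i\in[a,a+\ell)$. By symmetry, assume $a=x$.

- If $e$ leaves $A_i$, then $x\le R_i<d_H(S_i,v)\le x+\ell$.
- If $e$ enters $B_i$, then $a\le y\le R_i<\frac12$. Hence $a+\ell\ge1-y>\frac12>R_i$.

So $e$ is never cut at $i$ if $a\ge\frac12$. If $a<\frac12$, then
$$\Pr[a\le R_i<a+\ell]\le\frac{e^{\lambda(a+\ell)}-e^{\lambda a}}{L}=(e^{\lambda\ell}-1)\Bigl(\Phi(a)+\frac1L\Bigr)\le2\lambda\ell\Bigl(\Phi(a)+\frac1L\Bigr).$$
Given that $e$ is active at $i$, it retires there with probability $\Phi(a)$. Summing over all nodes,
$$\Pr[e\in F]\le2\lambda\ell\sum_i\Bigl(\Pr[e\text{ retires at }i]+\frac1L\Pr[e\text{ is active at }i]\Bigr)\le4\lambda\ell=\gamma(m)\,\ell .\qquad\blacksquare$$

From now on, fix the digraph $G$ and its set $T$ of $k$ terminals. A *$\delta$-chain* is a sequence of vertices $p_1,\dots,p_r$ with $d_G(p_i,p_j)\le\delta$ for all $i\le j$. A single vertex is a $\delta$-chain, and so is any directed path of length at most $\delta$.

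**Lemma 2.** *Let $H$ be a subgraph of $G$, and let $P$ be a $\delta$-chain of vertices of $H$. We can sample $F\subseteq E(H)$ with $\Pr[e\in F]\le2\gamma(k)\ell(e)/\delta$ such that the following holds. If a path in $H-F$ from a terminal $s$ to a terminal $t$ meets $P$, then $d_G(s,t)\le4\delta$.*

*Proof.* For each terminal $t$ of $H$, let $\rho(t)$ be the largest index $i$ with $d_G(p_i,t)\le\delta$, or $0$ if there is none. Then
$$d_G(p_i,t)\le2\delta\ \text{ for } i\le\rho(t),\qquad d_G(p_i,t)>\delta\ \text{ for } i>\rho(t).$$
Let $\rho_1<\dots<\rho_m$ be the distinct values of $\rho$, so $m\le k$. Define
$$S_j=\{p_i:i>\rho_j\},\qquad T_j=\{t:\rho(t)\le\rho_j\}.$$
Since $d_H\ge d_G$, these sets form a Monge instance of width $\delta$ in $H$. Apply Lemma 1 to it. If $p_i$ still reaches a terminal $t$ afterwards, then $i\le\rho(t)$, and so $d_G(p_i,t)\le2\delta$.

Now do the same with all arcs and the chain reversed. This ensures that $d_G(s,p_i)\le2\delta$ whenever a terminal $s$ still reaches $p_i$. Let $F$ be the union of the two cuts. The claim follows from the triangle inequality. $\blacksquare$

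## 3 Planar Digraphs

In this section we prove Theorem 1 for planar digraphs, in a form that we reuse in Section 4. Connectivity and spanning trees refer to the underlying undirected graph. A *root path* of a rooted tree is the path from a vertex to the root.

### 3.1 Random layers

**Lemma 3.** *Let $K$ be a connected subgraph of $G$ whose arcs have length at most $\delta/4$. We can sample a set $F\subseteq E(K)$, a partition of $V(K)$ into layers $L_1,L_2,\dots$, and a rooted spanning tree of $K$, such that:*

1. *every directed path in $K-F$ lies in two consecutive layers;*
2. *for every root path $P$ and every $i$, the set $P\cap L_i$ can be ordered as a $\delta$-chain;*
3. *$\Pr[e\in F]\le8\ell(e)/\delta$ for every arc $e$.*

*Proof.* Choose a root $r$ and let $V_0=\{r\}$. For $i=1,2,\dots$, draw $R_i$ uniformly from $[3\delta/4,\delta]$ and do the following.

- If $i$ is odd, let $V_i=\{v:d_K(V_{i-1},v)\le R_i\}$ and cut all arcs leaving $V_i$.
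- If $i$ is even, let $V_i=\{v:d_K(v,V_{i-1})\le R_i\}$ and cut all arcs entering $V_i$.

Since $K$ is connected and its arcs are short, the set grows at least once in every two steps until it equals $V(K)$. Put $L_1=V_1$, and $L_i=V_i\setminus V_{i-1}$ for $i\ge2$.

Attach $V_i\setminus V_{i-1}$ to $V_{i-1}$ by the shortest-path forest of step $i$. These forests together form a spanning tree. A root path meets each layer in a single directed path of length at most $\delta$, which proves (2).

Suppose that a directed path visits $L_a$ and $L_b$ with $b\ge a+2$. Then it crosses the boundaries of both $V_a$ and $V_{a+1}$ in the same direction. One of these two crossings was cut. This proves (1).

For (3), fix $e=(u,v)$. Let $j$ be the first odd step with $d_K(V_{j-1},u)\le\delta$. No earlier odd step cuts $e$. The index $j$ is determined by the earlier radii, so step $j$ cuts $e$ with probability at most $4\ell(e)/\delta$.

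After step $j$ we have $d_K(V_j,u)\le\delta/2$. Indeed, if $u\notin V_j$, consider the last vertex of $V_j$ on a shortest path from $V_{j-1}$ to $u$. Its distance from $V_{j-1}$ exceeds $R_j-\delta/4\ge\delta/2$.

Hence both $u$ and $v$ are within distance $3\delta/4$ from $V_j$, and both belong to $V_{j+2}$. So no later odd step cuts $e$. The even steps are symmetric. $\blacksquare$

### 3.2 Separators made of root paths

We use two standard facts about tree decompositions. Every clique is contained in a bag. For every vertex set $X$, there is a *central* bag, whose deletion leaves no component with more than $|X|/2$ vertices of $X$.

The next lemma is known [Epp00, DMW17]. It is usually stated for breadth-first search trees, so we include the proof.

**Lemma 4.** *A connected graph of Euler genus at most $g$, with any rooted spanning tree, has a tree decomposition in which each bag is a union of at most $2g+3$ root paths.*

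*Proof.* Take a cellular embedding of Euler genus at most $g$. Add edges, possibly loops or parallel edges, until every face has at most three corners. Choose a spanning tree $\tau^*$ of the dual that uses only duals of non-tree edges. By Euler's formula, at most $g$ edges belong to neither tree. Call the root paths of their endpoints *special*.

The bag of a face consists of the special paths and the root paths of its corners. Every edge lies in the bag of an incident face. Vertices on special paths lie in every bag.

Any other vertex $v$ lies in the bags of exactly those faces that touch its subtree. We show by induction from the leaves that these faces are connected in $\tau^*$. Two consecutive faces around $v$ are separated by one of the following:

- an edge whose dual is in $\tau^*$, in which case they are adjacent in $\tau^*$;
- the edge to a child of $v$, in which case they are connected by induction;
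- the edge to the parent of $v$, which occurs at most once in the cyclic order.

So all faces around $v$ are connected. The connected set belonging to each child contains one of them. $\blacksquare$

**Definition 1.** A subgraph-closed class of graphs is *$(q,c)$-separable* if the following holds for every graph $H$ in the class and every $X\subseteq V(H)$. There is a set $Z$ of at most $q$ vertices such that, for every component $K$ of $H-Z$ and *every* rooted spanning tree of $K$, deleting at most $c$ root paths leaves no component of $K$ with more than $|X|/2$ vertices of $X$.

By Lemma 4, planar graphs are $(0,3)$-separable.

### 3.3 The algorithm

Let $\delta=\Delta/4$. First put every arc longer than $\delta/4$ into $F$ and remove it from the graph. Then run the following procedure on each remaining component. The procedure records its cuts in $F$ but does not remove those arcs. Every call to a lemma uses fresh randomness.

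> **Decompose**$(H)$
>
> 1. Let $X=T\cap V(H)$. If $|X|\le1$, return.
> 2. Take $Z$ from Definition 1. For each $z\in Z$, apply Lemma 2 to $H$ with the chain $(z)$.
> 3. For each component $K$ of $H-Z$:
>    - (a) Apply Lemma 3 to $K$. Choose at most $c$ root paths of the resulting tree as in Definition 1.
>    - (b) For each chosen path $P$ and each $i$, apply Lemma 2 to $K[L_{i-1}\cup L_i\cup L_{i+1}]$ with the chain $P\cap L_i$.
> 4. Delete $Z$ and the vertices of all chosen paths. Recurse on each remaining component.

**Lemma 5.** *If the underlying graph of $G$ belongs to a $(q,c)$-separable class with $c\ge1$, then $F$ is an $O((q+c)\log k\log\log k)$-Lipschitz quasipartition of $T$ at scale $\Delta$.*

*Proof.* We show by induction on the recursion that $d_G(s,t)\le\Delta$ for every path $Q$ in $H-F$ from a terminal $s$ to a terminal $t$. If $|X|\le1$, then $s=t$. If $Q$ meets $Z$, then step 2 gives $d_G(s,t)\le4\delta=\Delta$.

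Otherwise $Q$ lies in a component $K$ of $H-Z$. Suppose that it meets a chosen path $P$ in layer $L_i$. By Lemma 3(1), $Q$ lies in $K[L_{i-1}\cup L_i\cup L_{i+1}]$, so step 3(b) gives the bound. In the remaining case, $Q$ lies in a single recursive instance.

Now fix an arc $e$. If it is longer than $\delta/4$, then $\Pr[e\in F]=1\le4\ell(e)/\delta$.

Otherwise, note that the instances at one level of the recursion are vertex-disjoint. The number of terminals at least halves from one level to the next. So $e$ takes part in at most $\log k$ calls that get past step 1.

In each such call, $e$ is exposed to one application of Lemma 3 and at most $q+3c$ applications of Lemma 2. The latter count holds because $e$ lies in at most three of the subgraphs $K[L_{i-1}\cup L_i\cup L_{i+1}]$. The bounds in these lemmas hold conditionally on all earlier choices. Therefore
$$\Pr[e\in F]\le\log k\cdot\bigl(8+2(q+3c)\gamma(k)\bigr)\,\ell(e)/\delta .\qquad\blacksquare$$

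Taking $(q,c)=(0,3)$ proves Theorem 1 for planar digraphs.

## 4 Minor-Free Digraphs

It remains to show that $K_h$-minor-free graphs are separable. In a tree decomposition, the *torso* of a bag is the subgraph that it induces, with its intersection with each neighboring bag made into a clique.

**Theorem 4 (Robertson and Seymour [RS03]).** *For every $h$ there is $q=q(h)$ such that every $K_h$-minor-free graph has a tree decomposition with the following property. Each torso, after the deletion of at most $q$ vertices called apices, can be written as $G_0\cup G_1\cup\dots\cup G_p$ with $p\le q$, where:*

- *$G_0$ is embedded in a surface of Euler genus at most $q$;*
- *the vortices $G_1,\dots,G_p$ are pairwise vertex-disjoint;*
- *there are disjoint discs $\mathbb D_1,\dots,\mathbb D_p$ whose interiors avoid $G_0$, and $V(G_0)\cap V(G_i)$ is the set of vertices of $G_0$ on the boundary of $\mathbb D_i$;*
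- *$G_i$ has a path decomposition $(W_x)$ of width at most $q$, indexed by these boundary vertices in their order along the disc, with $x\in W_x$.*

For fixed $h$, such a decomposition can be computed in polynomial time [DHK05, GKR13]. Our treatment of vortices follows [Gro03, DMW17].

**Lemma 6.** *$K_h$-minor-free graphs are $(q,O(q^2))$-separable, where $q=q(h)$.*

*Proof.* Given $H$ and $X$, take the decomposition of Theorem 4 and a central bag $B$ for $X$. Let $Z\subseteq B$ be the set of apices of its torso.

Let $K$ be a component of $H-Z$ with a rooted spanning tree $\tau$. We may assume that $K$ has more than $|X|/2$ vertices of $X$, so $K$ meets $B$. Re-root $\tau$ at a vertex of $B$. Each new root path is covered by two old ones, so this costs only a factor of two.

*Restricting to the torso.* Define a graph $K'$ on $V(K)\cap B$. Two vertices are adjacent in $K'$ if they are adjacent in $K$, or if both have a neighbor in the same component of $K-B$.

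The components of $K-B$ are components of $H-B$, and the neighborhood of each is a clique in the torso. Hence $K'$ is a subgraph of $G_0\cup\dots\cup G_p$.

Join each non-root vertex of $K'$ to its nearest proper $\tau$-ancestor in $B$. This gives a rooted spanning tree $\tau'$ of $K'$. Each of its root paths is contained, as a vertex set, in a root path of $\tau$.

*Replacing the vortices.* Call a vertex of $K'$ *ordinary* if it belongs to no vortex. All edges of $K'$ at an ordinary vertex lie in $G_0$.

Build a graph $\Gamma$ on the ordinary vertices, all boundary vertices of the discs, and new vertices $z_0,\dots,z_p$. Its edges are:

- the edges of $K'$ that lie in $G_0$;
- edges between consecutive boundary vertices of each disc;
- for each $i\ge1$, edges from $z_i$ to all boundary vertices of $\mathbb D_i$;
- edges from $z_0$ to $z_1,\dots,z_p$, and to the root of $\tau'$ if that root is ordinary.

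The first three kinds of edges can be drawn on the surface. One edge at $z_0$ can be added as a pendant edge, and each other edge at $z_0$ raises the Euler genus by at most two. So $\Gamma$ has Euler genus at most $3q$.

Define a spanning tree of $\Gamma$ with root $z_0$ as follows. All neighbors of $z_0$ are its children. The boundary vertices of $\mathbb D_i$ are children of $z_i$. Every other ordinary vertex keeps its parent from $\tau'$.

A root path of this tree consists of part of a root path of $\tau'$, at most one boundary vertex, and some of the $z_i$. By Lemma 4, $\Gamma$ has a tree decomposition whose bags are unions of at most $6q+3$ such paths.

*Restoring the vortices.* In each bag, replace every boundary vertex $x$ by $W_x$, and then discard all vertices outside $K'$. We claim that the result is a tree decomposition of $K'$.

Every vertex and edge of $K'$ is covered, because $x\in W_x$ and each vortex edge lies in some $W_x$. For a vortex vertex $v$, the vertices $x$ with $v\in W_x$ form a path in $\Gamma$. The bags meeting this path form a subtree, which proves the claim.

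Each new bag is covered by at most $(6q+3)(q+2)$ root paths of $\tau$.

*Choosing the separator.* For each component $C$ of $K-B$, the set $N_K(C)$ is a clique in $K'$. Attach a leaf bag $C\cup N_K(C)$ to a bag containing this clique. We obtain a tree decomposition of $K$. Take a central bag for $X\cap V(K)$.

If it is not one of the added leaves, delete the root paths that cover it.

If it is the leaf for a component $C$, delete the root paths that cover its neighboring bag instead. They contain $N_K(C)$. So each remaining component lies either in $C$ or in a component of $K-(C\cup N_K(C))$. The former has at most $|X|/2$ vertices of $X$ by the choice of $B$, and the latter by the choice of the central bag. $\blacksquare$

*Proof of Theorem 1.* Combine Lemmas 5 and 6. Besides the decomposition of Theorem 4, the algorithm uses only shortest paths, spanning trees and central bags. The instances at each of its $O(\log k)$ levels are disjoint, so it runs in polynomial time. $\blacksquare$

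## 5 Application: Directed Cut Problems

We prove the upper bounds of Theorem 3 by standard rounding. Let $\beta=O_h(\log k\log\log k)$ be the constant of Theorem 1 for the at most $2k$ endpoints of the pairs. Write $d_i$ for the distance from $s_i$ to $t_i$ under lengths $\ell$.

**Multicut.** By linear programming duality, the maximum multicommodity flow equals
$$\min\Bigl\{\sum_ew(e)\ell(e):\ d_i\ge1\text{ for all }i\Bigr\}.$$
Apply Theorem 1 to an optimal $\ell$ with $\Delta=1/2$. The result is a multicut whose expected capacity is at most $2\beta$ times the flow.

**Sparsest cut.** We may assume that each $s_i$ reaches $t_i$, since otherwise both optima are zero. The maximum concurrent flow equals
$$\varphi=\min\Bigl\{\sum_ew(e)\ell(e):\ \sum_iD_id_i\ge1\Bigr\}.$$
Fix an optimal $\ell$. Assign each pair with $d_i>0$ to the largest integer $j$ with $2^{j+1}<d_i$. Let $D^{(j)}$ be the total demand assigned to $j$. Since $2^j\ge d_i/4$, we have $\sum_j2^jD^{(j)}\ge1/4$.

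For each of the at most $k$ values of $j$ that occur, set the length of every arc with $\ell(e)\le2^j/n$ to zero. Let $F_j$ be the set given by Theorem 1 for these lengths at scale $2^j$. A simple path loses less than $2^j$ in length, so $F_j$ separates all pairs assigned to $j$.

An arc $e$ can belong to $F_j$ only if $2^j<n\ell(e)$. Hence
$$\sum_j2^j\Pr[e\in F_j]\le\sum_{j:\,2^j\le\ell(e)}2^j+\sum_{j:\,\ell(e)<2^j<n\ell(e)}\beta\,\ell(e)\le(2+\beta\lceil\log n\rceil)\,\ell(e).$$
Multiply by $w(e)$ and sum over all arcs. It follows that some $j$ satisfies
$$\mathbb E[w(F_j)]/D^{(j)}\le4(2+\beta\lceil\log n\rceil)\,\varphi .$$

For both problems, repeated sampling and Markov's inequality give the algorithms. The lower bounds are proved in Appendix A. $\blacksquare$

## Appendix A: The Lower Bound

We prove Theorem 2 and the lower bounds of Theorem 3. The counting is similar to that of Saks, Samorodnitsky and Zosin [SSZ04], whose instances are high-dimensional grids. We use a recursion that stays planar.

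### A.1 The construction

Fix an integer $M\ge2$. We build digraphs $J_0,\dots,J_M$, each with an *entry* $a$ and an *exit* $b$. There are two kinds of arcs:

- a *paid* arc has length $1/M$ and capacity $1$;
- a *free* arc has length $0$ and capacity $M^{M+1}$.

The digraph $J_0$ is a single paid arc $(a,b)$.

To build $J_j$, take $M$ disjoint copies of $J_{j-1}$, called its *children*, with entries $a_i$ and exits $b_i$. Add new vertices $a$ and $b$ and the free arcs
$$(b_i,a_{i+1})\ \text{ for } i<M,\qquad (a,a_i)\text{ and }(b_i,b)\ \text{ for } i\le M .$$
The *pair* of this copy of $J_j$ is $(a_1,b_M)$, and its demand is $M^{j-1}$.

The instance is $J_M$, with the pairs of all the copies in it. It has $M^M$ paid arcs and at most $4M^M$ vertices. Given $n$, take the largest $M$ with $4M^M\le n$ and add isolated vertices. Then $M=\Omega(\log n/\log\log n)$.

**Claim 1.** *$J_M$ is acyclic and planar, and has treewidth at most 3.*

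*Proof.* We argue by induction on $j$. Listing $a$, then the children in order, and then $b$ gives a topological order of $J_j$.

Draw the children from left to right along a line, with $a$ above the line and $b$ below it. This drawing is planar and has $a$ and $b$ on the outer face, as the induction requires.

For treewidth, take a path of bags $\{a,b,x,y\}$, where $x,y$ range over consecutive terms of $a_1,b_1,\dots,a_M,b_M$. Attach the decomposition of child $i$ to the bag containing $a_i$ and $b_i$. $\blacksquare$

Call a copy *dead* for an arc set $F$ if all its paid arcs belong to $F$.

**Claim 2.** *Every pair is at distance at least 1. If a set $F$ of paid arcs separates the pair of a copy, then some child of that copy is dead.*

*Proof.* By induction, every path from the entry of a copy to its exit uses a paid arc. Also by induction, each paid arc of a copy is the only paid arc on some such path.

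A copy can be entered only at its entry and left only at its exit. Since $J_M$ is acyclic, a path from $a_1$ to $b_M$ stays in its copy and avoids $a$ and $b$. It therefore traverses all $M$ children, and has length at least 1.

If no child is dead, then each child has an entry-to-exit path avoiding $F$. Joining these paths connects $a_1$ to $b_M$. $\blacksquare$

### A.2 The analysis

**Claim 3.** *A set $F$ of paid arcs that separates all pairs has $|F|\ge(1-1/e)M^M$.*

*Proof.* By Claim 2, every copy of $J_j$ with $j\ge1$ has a dead child. By induction, at most $(M-1)^j$ of its paid arcs lie outside $F$. Hence $|F|\ge M^M-(M-1)^M\ge(1-1/e)M^M$. $\blacksquare$

*Proof of Theorem 2.* A $\beta$-Lipschitz quasipartition at scale $1/2$ separates all pairs. With probability 1 it contains no free arc. By Claim 3,
$$(1-1/e)M^M\le\mathbb E|F|\le M^M\cdot2\beta/M .$$
So $\beta\ge(1-1/e)M/2$. $\blacksquare$

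Zero and infinite distances are not essential here. Give the free arcs a sufficiently small positive length, and add the reverse of every arc with length 1. The pairs remain at distance at least 1. If $\beta\le M$, then with probability at least $1/2$ no free arc is cut, and the bound loses only a factor of two.

*Proof of the lower bounds in Theorem 3.* The lengths above satisfy $\sum_ew(e)\ell(e)=M^{M-1}$, and every pair is at distance at least 1.

For multicut, the maximum flow is therefore at most $M^{M-1}$. Every multicut has capacity at least $(1-1/e)M^M$, by Claim 3 and the large capacity of the free arcs. So the gap is $\Omega(M)$.

For sparsest cut, the copies of $J_j$ carry total demand $M^{M-1}$ for each $j=1,\dots,M$. The total demand is thus $M^M$, and the concurrent flow is at most $1/M$. A cut containing a free arc has sparsity at least 1.

Consider a set $F$ of paid arcs. The maximal dead copies are disjoint. By Claim 2, every separated pair belongs either to a copy inside a maximal dead copy (possibly that copy itself), or to the parent of a maximal dead copy.

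A maximal dead copy of $J_j$ contributes $M^j$ arcs to $F$. The pairs inside it have total demand $jM^{j-1}\le M^j$, and the pair of its parent has demand $M^j$. Hence $F$ separates demand at most $2|F|$.

Every cut therefore has sparsity at least $1/2$, and the gap is at least $M/2$. $\blacksquare$
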